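\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\Om}{\Omega}
\newcommand{\vf}{\varphi}
\newcommand{\po}{\partial}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
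\newtheorem{lemma}{Lemma}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem*{problem}{Main Problem}
\newtheorem*{prob}{Reduced Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Flows past a finite wing]{Steady three-dimensional Euler flows past a finite wing with trailing vortex sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct steady solutions of the three-dimensional incompressible Euler equations outside a compact wing, with free vortex sheets which leave the trailing edges and extend to infinity. The velocity is bounded and irrotational off the sheets, and the whole fluid has one Bernoulli constant. The wing experiences a positive lift and a positive induced drag, given to leading order by the formulas of Lanchester and Prandtl. The wing is an arbitrary smooth symmetric body with an open duct at each tip; the ducts are prolonged and slightly bent in the course of the construction. The main difficulties are the infinite length of the sheets, the standing waves which they carry, and the slow settling of the wake. They are handled by a spectral analysis of a pair of swirling vortex tubes and by weighted estimates which improve near the tubes.
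\end{abstract}

\maketitle

\section{Introduction}

The wing theory of Lanchester \cite{Lan} and Prandtl \cite{Pra} rests on a three-dimensional picture. A finite wing carries a circulation $\Gamma$. Vortex lines cannot end in the fluid, so they are shed from the wing and trail behind it to infinity, where they form two counter-rotating vortices at a distance $b$. At unit density and speed $|\uu_\infty|$, the wing feels the lift $|\uu_\infty|\Gamma b$ and an induced drag, which is the kinetic energy left in the wake per unit length. In this theory the wake is prescribed and not solved for. As far as we know, it has remained open whether the Euler equations have any solution of this kind. We construct such solutions here.

For plane potential flows, a sharp trailing edge selects a circulation and produces lift without any wake; see Bers \cite{Bers} and Finn and Gilbarg \cite{FG1}. In three dimensions a potential flow exerts no force on a compact body, even if the fluid is compressible \cite{FG2}. The free wake is therefore indispensable. Cavity flows \cite{GLS} have a free wake and a drag, but the wake is a region of dead water, and the classical existence theory is planar or axisymmetric.

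The closest earlier work is that of Chen, Xin and Zang \cite{CXZ}. They obtained two-dimensional subsonic flows past a thin cusped profile with a vortex line attached to the trailing edge. Chen, You and Zang \cite{CYZ} treated a profile in a nozzle; their introduction also describes the extension of \cite{CXZ} to the whole plane by J.~Chen. For contact discontinuities in plane nozzles see \cite{Bae,CHWX,CDY}, and for axisymmetric ones see \cite{BY,Park}. Steady ring-shaped vortex sheets without a body were constructed in \cite{MS}; see also \cite{GNS} for bubbles and a rigidity theorem for spherical sheets. The linear lifting surface problem, with a prescribed wake, was analyzed recently in \cite{Oz}. None of these works gives a free wake behind a finite wing. Nor is Prandtl's flat wake an obvious starting point for a perturbation argument: with elliptic loading it is not a weak solution of the Euler equations, because it requires a force at its two edges \cite{LNS}.

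We start from a wake which is already rolled up. Its cross-section is the pair of hollow vortices of Pocklington \cite{Poc,CWW}. Each hollow core is filled with a uniform axial stream, whose speed is fixed by Bernoulli's law as in \cite{Bat}. The wing has an open duct at each tip, and a tubular vortex sheet leaves the trailing edge of each duct. The sheets are free boundaries. The velocities on their two sides are not parallel, and this makes the equation for the sheets elliptic. As in \cite{CXZ}, we solve a fixed boundary value problem for given sheets and then solve the equation for the pressure jump. There are three new difficulties.

First, the linearized operator is not invertible. The sheets carry standing helical waves, and its symbol is also singular at wave number zero. In addition, the modes of Kelvin--Helmholtz type which grow downstream must be absent. We solve the equation from downstream infinity, in the spirit of \cite{DR}, and let the solution determine the shape of the ducts. The essential point is that the real poles of the inverse are simple, once a vertical displacement is measured by its slope.

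Second, the wake settles slowly. The downwash of the wing decays like $x^{-2}$ along the wake, so one expects the height of the tubes to converge only like $x^{-1}$. The inverse of the linearized operator loses two powers of $x$ on this mode, which a direct iteration cannot afford. We use the invariance under vertical translations and displace a whole cone around the wake, so that only the slope enters the nonlinear terms.

Third, the far field of a three-dimensional body decays too slowly to compensate the remaining loss of one power. We recover this power near the tubes, where it is needed, by a large-scale gradient estimate of the kind familiar from homogenization \cite{AL}.

In \S2 we formulate the problem and state the results. In \S3 the problem is transferred to a fixed domain. In \S4 we solve the fixed boundary value problem and expand the pressure jump. The linearized operator is studied in \S5. In \S6 we locate the sheets and compute the force.

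\section{Statement of the problem and the main result}

Consider the steady Euler equations with unit density,
\begin{equation}\label{euler}
\dv\uu=0,\qquad \dv(\uu\otimes\uu)+\nabla p=0 .
\end{equation}
We write $\xx=(x,y,z)$, $r=|\xx|$, $\rho=(y^2+z^2)^{1/2}$ and $\jp{t}=(1+t^2)^{1/2}$. The operators $\nabla'$ and $\Delta'$ act on $(y,z)$. A star denotes the mirror image in the plane $y=0$. All domains and flows will be symmetric about this plane.

{\bf Conditions on vortex sheets.} Let $(\uu,p)$ solve \eqref{euler} on both sides of a $C^1$ surface $\Sigma$ with normal $\nn$, and have traces $(\uu^\pm,p^\pm)$ on it. It is a weak solution across $\Sigma$ if
\begin{equation}\label{RH}
\uu^\pm\cdot\nn=0,\qquad [p]:=p^+-p^-=0\qquad\text{on }\Sigma .
\end{equation}

\begin{definition}
Let $B\subset\R^3$ be compact. A triple $(\uu,p,\Sigma)$ is a {\bf wing solution} past $B$ with free stream $\uu_\infty$ if the following hold:
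\begin{enumerate}
\item $\Sigma$ is a $C^1$ surface which extends to infinity and whose boundary lies on $\po B$;
\item in $\R^3\setminus(B\cup\Sigma)$ one has $\dv\uu=0$, $\curl\uu=0$ and $p=\frac12(|\uu_\infty|^2-|\uu|^2)$;
\item $\uu$ is bounded and continuous up to $\po B$ and $\Sigma$ from each side, edges included;
\item $\uu\cdot\nn=0$ on $\po B$, the conditions \eqref{RH} hold, and $\uu^+\ne\uu^-$ everywhere on $\Sigma$;
\item $\uu(\xx)\to\uu_\infty$ as the distance from $\xx$ to $B\cup\Sigma$ tends to infinity.
\end{enumerate}
\end{definition}

A wing solution is a weak solution of \eqref{euler} outside $B$. Condition (3) contains the Kutta condition. The force on the wing is $\mathbf F=-\int_{\po B}p\,\nn\,dS$, where $\nn$ points into the fluid.

{\bf The background wake.} The plane flow in the next lemma is Pocklington's. We give a short proof in \S3 in the form needed here; see \cite{CWW} for a general theory.

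\begin{lemma}\label{lem-pair}
For every large $d$ there are a bounded simply connected domain $D\subset\{y>0\}$ of the $(y,z)$-plane, a number $V=\frac1{2d}+O(d^{-2})$, and a harmonic function $\psi$ on $E=\R^2\setminus\overline{D\cup D^*}$, odd in $y$, with the following properties. Set $\vv=(-\psi_z,\psi_y)$.
\begin{enumerate}
\item $\po D$ is analytic and has length $2\pi$. Its arclength parametrization satisfies $Y(\theta)=(d+\cos\theta,\sin\theta)+O(d^{-1})$ in $C^3(\T)$, where $\T=\R/2\pi\mathbb Z$.
\item $\vv=Y'(\theta)$ on $\po D$, and $\psi-Vy=O(\rho^{-1})$ as $\rho\to\infty$.
\item $\mathsf K:=\frac12\int_E|\vv-V\ee_z|^2=2\pi\log d+O(1)$.
\end{enumerate}
\end{lemma}

Let $\nn(\theta)$ be the outer normal and $\kappa(\theta)$ the curvature of $\po D$. For $U>0$ put
\[
W=\sqrt{1+U^2},\qquad \uu_\infty=(U,0,V),\qquad
\uu_c=\begin{cases}(U,\vv)&\text{in }\R\times E,\\ (W,0,0)&\text{in }\R\times(D\cup D^*).\end{cases}
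\]
The speed is $W$ on both sides of the two cylinders, so $\uu_c$ satisfies \eqref{RH}. We call $\R\times E$ the outer region and $\R\times(D\cup D^*)$ the inner region, and use the signs $+$ and $-$ for them. The circulation and the span of this wake are
\[
\Gamma=2\pi,\qquad b=\frac1\pi\oint_{\po D}y\,d\theta=2d+O(d^{-1}).
\]
The units of length and speed are thus the radius of a core and the swirl speed on it. Near $\R\times\po D$ we use the coordinates $(x,\theta,\nu)\mapsto(x,Y(\theta)+\nu\nn(\theta))$, $|\nu|<\frac12$.

\begin{definition}
A compact symmetric set $B_0\subset\{x\le0\}$ is an {\bf admissible body} if:
\begin{enumerate}
\item it is the closure of a connected open set, and its boundary is smooth in $\{x<0\}$;
\item $B_0\cap\{x\ge-1\}$ consists of $\{-1\le x\le0,\ |\nu|\le t_0(x)\}$ and its mirror image, where $t_0\in C^\infty([-1,\infty))$, $0<t_0<\frac18$ for $x<0$, and $t_0=0$ for $x\ge0$;
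\item $\Om_0:=\R^3\setminus(B_0\cup\Sigma_0)$ is connected, where $\Sigma_0=[0,\infty)\times(\po D\cup\po D^*)$.
\end{enumerate}
\end{definition}

An example is a smooth wing of any section, thickness and incidence, with a short open pipe attached to each tip. We always regard the two sides of $\Sigma_0$ as different parts of $\po\Om_0$. Set $\Om_+=\Om_0\cap\{x>0\}$.

\begin{problem}
Given an admissible body $B_0$, prolong its ducts to obtain a compact wing $B$, and find a wing solution past $B$ with free stream $\uu_\infty$ which converges to $\uu_c$ downstream.
\end{problem}

For fields on $G\subset\R^3$ and functions on $\R\times\T$ we use the norms
\[
\|F\|_{s,\beta;G}=\|\jp r^\beta F\|_{H^s(G)},\qquad |f|_{\sigma,\beta}=\|\jp x^\beta f\|_{H^\sigma(\R\times\T)}.
\]
We omit $G$ if it is the whole domain of $F$, and keep the second notation for restrictions to a half cylinder. A sheet is described by a pair $q=(\zeta(x),\eta(x,\theta))$, with the norm
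\[
\|q\|_\XX=\|\zeta\|_{L^2(\R)}+\|\jp x\zeta'\|_{H^s(\R)}+|\eta|_{s+\frac12,1}.
\]

\begin{main}
There is a bounded countable set $\mathcal N\subset(0,\infty)$, possibly empty, with the following property. Let $U\in(0,\infty)\setminus\mathcal N$ and $d\ge d_0(U)$. Let $B_0$ be any admissible body, $s\ge3$ an integer, and $\varepsilon>0$. Then for every sufficiently large $L$ there are a pair $q=(\zeta,\eta)$ supported in $x>0$ and a smooth function $t(x)$, positive on $(-\frac12,L)$ and zero elsewhere, such that $\|q\|_\XX+\|t\|_{C^s}\le\varepsilon$ and the following holds.

Let $B$ be the union of $B_0$, the duct
\[
\big\{(x,\,Y+(\eta+\nu)\nn+\zeta\ee_z):\ -1\le x\le L,\ \theta\in\T,\ |\nu|\le t_0(x)+t(x)\big\}
\]
and its mirror image. Let $\Sigma$ be the union of the tube
\[
\big\{(x,\,Y+\eta\nn+\zeta\ee_z):\ x\ge L,\ \theta\in\T\big\}
\]
and its mirror image. Then there is a wing solution $(\uu,p,\Sigma)$ past $B$ with free stream $\uu_\infty$. Its circulations around the two tubes are $\pm\Gamma$. For a diffeomorphism $\Psi:\Om_0\to\R^3\setminus(B\cup\Sigma)$, which preserves $x$ and is $C^1$-close to the identity,
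\begin{equation}\label{main-est}
\|\uu\circ\Psi-\uu_c\|_{s,\frac13;\Om_+}+\|\uu\circ\Psi-\uu_\infty\|_{s,\frac13;\Om_0\cap\{x<1\}}<\infty .
\end{equation}
\end{main}

\begin{remark}
We comment on the scope of this result.
\begin{enumerate}
\item The body $B_0$ is subject to no smallness condition. The ducts have walls of positive thickness and cusped trailing edges. Each side of a wall joins the sheet in a $C^{s-1}$ surface, and $\uu$ is $C^{s-2}$ up to it.
\item There are no external forces, no dead water and no sources. The ducts are open, and the fluid inside the tubes has the Bernoulli constant of the free stream. All large $U$ are allowed; this is the case in which the swirl is small compared with the flight speed.
\item The shape of the ducts is part of the solution. We do not assert that a wing fixed in advance has a steady wake, nor that the solution is unique or dynamically stable. The trailing edges of the ducts are the only sharp edges of $B$, and all the vorticity is shed there.
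\item The fluid is incompressible, as in Prandtl's theory. We do not treat the compressible case of \cite{CXZ}.
\end{enumerate}
\end{remark}

\begin{theorem}[Lift and induced drag]\label{thm-force}
For the solution in the {\bf Main Theorem},
\begin{equation}\label{force}
\mathbf F=\Gamma b\,\uu_\infty\times\ee_y+\Big(\mathsf K+|D|\big(V^2-(W-U)^2\big)\Big)\ee_x+2|D|V(W-U)\,\ee_z .
\end{equation}
The components of $\mathbf F$ in the directions of $\uu_\infty\times\ee_y$ and $\uu_\infty$ are therefore
\[
\mathrm{Lift}=|\uu_\infty|\,\Gamma b+O\Big(\frac{\log d}{d}\Big),\qquad
\mathrm{Drag}=\frac{\Gamma^2}{2\pi}\log b+O(1),
\]
with constants depending only on $U$. Both are positive if $d_0(U)$ is large enough.
\end{theorem}

\section{Reformulation of the {\bf Main Problem}}

\begin{proof}[Proof of Lemma \ref{lem-pair}]
Put $\omega=y-d+iz$, $\omega^*=-2d-\bar\omega$ and $\sigma=1/(2d)$. We seek $\po D$ in the form $|\omega|=1+h(\arg\omega)$, where $h\in C^{4,1/2}$ is even and has no Fourier modes $0,\pm1$. Set
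\[
\psi=\log|\omega|+g(\omega)-\log|\omega^*|-g(\omega^*)+Vy ,
\]
where $g$ is harmonic outside $D$, vanishes at infinity, and is chosen so that $\psi$ is constant on $\po D$. We have $\log|\omega^*|=\log|1+\sigma\bar\omega|+\mathrm{const}$ and $1/\omega^*=-\sigma/(1+\sigma\bar\omega)$. Hence $g$ is uniquely determined and depends smoothly on $(h,V,\sigma)$ near zero.

It remains to solve $\po_\nn\psi-c=0$ on $\po D$ with a constant $c$. At $(h,V,c,\sigma)=(0,0,1,0)$ the equation holds, and its linearization is
\[
\sum_m(|m|-1)h_me^{im\theta}+2(\dot V-\dot\sigma)\cos\theta-\dot c .
\]
This is an isomorphism in $(h,\dot V,\dot c)$ onto the even $C^{3,1/2}$ functions. The implicit function theorem gives a solution with $h,g,c-1=O(\sigma)$ and $V=\sigma+O(\sigma^2)$. A dilation by the factor $c$ and a renaming of $d$ normalize the speed to $1$ and the length to $2\pi$. A $C^2$ free boundary on which a harmonic function is constant and has constant nonzero normal derivative is analytic \cite{KN}. Finally $\|\nabla g\|_{L^2}=O(\sigma)$, so (3) reduces to the energy of two point vortices.
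\end{proof}

Put $\rho_0=2d$. For $\rho>\rho_0$ we have $\vv-V\ee_z=\nabla'\Phi$ with $\Phi=O(\rho^{-1})$. Thus $\uu_c-\uu_\infty$ and its derivatives are $O(\jp\rho^{-2})$.

\begin{lemma}\label{lem-ab}
There are fields $\ba,\bb$ on $\Om_0$, smooth up to the boundary, with $\curl\ba=0$, $\dv\bb=0$ and $\bb\cdot\nn=0$ on $\po\Om_0$. Outside a large ball both are equal to $\uu_c$ for $\rho\le x$, and to $\uu_\infty+O(r^{-2})$, with all derivatives, elsewhere.
\end{lemma}

\begin{proof}
Let $\vartheta(\xx/r)$ be smooth, equal to $1$ for $\rho\le x$ and to $0$ for $\rho\ge2x$. Outside a large ball, and for $\rho>x$, set
\[
\ba=\uu_\infty+\nabla(\vartheta\Phi),\qquad
\bb=\uu_\infty-\curl\big(\vartheta(\psi-Vy)\ee_x\big)+\vartheta_-(\xx/r)\,\xx/r^3 .
\]
The smooth function $\vartheta_-$ is supported in $x<0$ and chosen so that the total flux of $\bb$ through the sphere is zero. Since $\Om_0$ is connected, $\bb$ extends to the rest of $\Om_0$ as a smooth divergence-free field tangent to the boundary.

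To extend $\ba$, take a curve which comes from infinity along a generator of one cylinder, crosses the interior of $B_0$, and returns along a generator of the other. Its Biot--Savart field, with strength $2\pi$ and the proper orientation, is irrotational in $\Om_0$ and has the same circulations around the tubes as $\ba$. Outside the ball, $\Om_0$ has two simply connected components and one whose homology is generated by a loop around a tube. The two fields therefore differ there by a gradient. Cutting off its potential, we extend $\ba$ to a closed one-form on $\Om_0$. To make it smooth up to the boundary, pull it back by a map which pushes a compact part of $\po\Om_0$ into the interior. Finally, average both fields with their mirror images.
\end{proof}

Let $P$ be the orthogonal projection of $L^2(\Om_0)^3$ onto the space of all square integrable gradients of single-valued functions. Then $F-PF$ is divergence free and tangent to the boundary. The field
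\begin{equation}\label{u0}
\uu_0=\ba-P(\ba-\bb)=\bb+(I-P)(\ba-\bb)
\end{equation}
is irrotational, divergence free and tangent to $\po\Om_0$. It is the flow past $B_0$ with two rigid semi-infinite pipes.

{\bf Change of variables.} Fix a smooth cut-off $\chi$ equal to $1$ on $[-\frac14,\frac14]$ and supported in $(-\frac12,\frac12)$. Put $x_1=100\rho_0$ and
\[
\CC=\Om_0\cap\{x>x_1,\ \rho<x/8\},\qquad T=\Om_0\cap\{x>x_1,\ \rho<\rho_0\}.
\]
Let $\XX$ be the space of real pairs $q$ of finite norm which are supported in $x\ge2x_1$. Extend $\eta$ to each side of the cylinder by $\tilde\eta=\chi(\nu)\,(\phi_{|\nu|}*\eta)$, where $\phi_{|\nu|}$ is a compactly supported mollifier of width $|\nu|$. Then $\|\tilde\eta\|_{s+1,1}\le C|\eta|_{s+\frac12,1}$. Fix a smooth function $t_L(x)$ which is positive on $(-\frac12,L)$ and zero elsewhere. For small $q$ and $\delta\ge0$ define
\begin{equation}\label{Xi}
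\Psi=\mathrm{id}+\Xi,\qquad \Xi=\Xi_1+\Xi_2,\qquad
\Xi_1=\zeta(x)\chi(4\rho/x)\ee_z,\qquad \Xi_2=\big(\tilde\eta\pm\delta t_L\chi(\nu)\big)\nn .
\end{equation}
The sign is $+$ on the outer side and $-$ on the inner side, and $\Xi_2$ is extended by symmetry. We have $\Psi=\Psi_1\circ\Psi_2$ with $\Psi_j=\mathrm{id}+\Xi_j$. The map $\Psi_2$ is monotone along the normals on each side, and $\Psi_1$ is a vertical shear. Hence $\Psi$ maps $\Om_0$ diffeomorphically onto $\R^3\setminus(B\cup\Sigma)$, with $B$ and $\Sigma$ as in the {\bf Main Theorem} and $t=\delta t_L$.

We look for the velocity in the form
\begin{equation}\label{ansatz}
\uu\circ\Psi=\uu_\infty+D\Psi^{-\top}(\uu_0-\uu_\infty+\nabla\vf).
\end{equation}
It is irrotational and has the circulations of $\uu_0$. Note that the free stream is not pulled back. With $J=\det D\Psi$ and $A=JD\Psi^{-1}D\Psi^{-\top}$, the field $\uu$ is divergence free and tangent to the boundary exactly when
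\[
JD\Psi^{-1}\uu_\infty+A(\uu_0-\uu_\infty+\nabla\vf)
\]
has these properties in $\Om_0$. The first term is divergence free by Piola's identity, so only its normal trace matters. We replace it by
\[
Z=(\det D\Psi_2)\,D\Psi_2^{-1}\big(\uu_\infty-U\zeta'(x)G\big),\qquad G=(0,-\po_z,\po_y)\big(y\chi(\rho/4\rho_0)\big).
\]
Since $G=\ee_z$ for $\rho\le\rho_0$, the field $Z$ is divergence free and agrees with $JD\Psi^{-1}\uu_\infty$ near $\po\Om_0$. Moreover $Z=\uu_\infty$ for $\rho\ge2\rho_0$. It therefore suffices to solve
\begin{equation}\label{fixed}
\nabla\vf=-P\big((A-I)(\uu_0-\uu_\infty+\nabla\vf)+Z-\uu_\infty\big).
\end{equation}
On the right-hand cylinder, for $x\ge x_1$, set
\[
\TT(q,\delta)=\tfrac12\big[\,|\uu\circ\Psi|^2\,\big].
\]
For $x\ge L$ the two sides of the cylinder have the same image, and $\TT=-[p]$.

\begin{prob}
Find $q\in\XX$, $\delta>0$ and a solution of \eqref{fixed} such that $\TT(q,\delta)=0$ for $x\ge L$.
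\end{prob}

\section{Solution to a fixed boundary value problem in $\Om_0$}\label{sec-fixed}

We first estimate $P$ in weighted spaces, then improve the estimates near the tubes, and finally solve \eqref{fixed}. Let $P_c$ be the analogue of $P$ on $\Om_c=\R\times(E\cup D\cup D^*)$. The constants in this section may depend on $U,d,B_0,s$. They depend on $L$ only when written $C_L$. The domains have bounded geometry, so local regularity for the Neumann problem turns weighted $L^2$ estimates into weighted $H^s$ estimates. We use this without further comment.

{\bf Step 1. Estimates in the whole domain.} We use a Saint-Venant type argument.

\begin{lemma}\label{lem-w}
For $0\le\beta\le\frac54$, the operators $P$ and $P_c$ are bounded in $\|\cdot\|_{0,\beta}$ and in $\|\cdot\|_{s,\beta}$. On the inner part $T^-$ of $T$, for every $\gamma\ge0$,
\[
\|PF\|_{0,\gamma;T^-}\le C\big(\|F\|_{0,\gamma;T^-}+\|F\|_{0,0}\big).
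\]
\end{lemma}

\begin{proof}
Let $\nabla\vf=-PF$ and $\beta>0$. For large $\tau$ let $S_\tau$ be the part of $\{r=\tau\}$ in the outer end, $G_\tau$ the part of this end beyond $S_\tau$, and $c_\tau$ the mean of $\vf$ on $S_\tau$. The field $\nabla\vf+F$ is orthogonal to every square integrable gradient. Testing with approximations of $(\vf-c_\tau)1_{G_\tau}$ gives, for almost every $\tau$,
\[
\int_{G_\tau}|\nabla\vf|^2\le\int_{G_\tau}|F||\nabla\vf|+\|\vf-c_\tau\|_{L^2(S_\tau)}\big(\|\po_r\vf\|_{L^2(S_\tau)}+\|F\|_{L^2(S_\tau)}\big).
\]
After rescaling, $S_\tau$ is the unit sphere minus finitely many shrinking holes. Functions extend into the holes with uniformly bounded Dirichlet integral. By Rellich's theorem, the lower limit of the first nonzero Neumann eigenvalue is at least $2$ (compare \cite{RT}). Since $2>(\frac43)^2$, for $\tau\ge R_0$ we get
\[
\|\vf-c_\tau\|_{L^2(S_\tau)}\le\tfrac34\tau\|\nabla_{S_\tau}\vf\|_{L^2(S_\tau)} .
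\]
Multiply by $\tau^{2\beta-1}$ and integrate over $(R_0,M)$. With $r_M=\min(r,M)$ and norms in $L^2(G_{R_0})$,
\[
\frac1{2\beta}\|r_M^\beta\nabla\vf\|^2\le\frac38\|r_M^\beta\nabla\vf\|^2+C\|r^\beta F\|\,\|r_M^\beta\nabla\vf\|+C\|\nabla\vf\|^2 .
\]
As $\beta<\frac43$ and $\|\nabla\vf\|\le\|F\|_{0,0}$, we can absorb the first term on the right and let $M\to\infty$. In an inner end use the sections $\{x=\tau\}$. Their Poincar\'e constant is bounded, so every exponent is allowed. The proof for $P_c$ is the same.
\end{proof}

{\bf Step 2. Estimates near the tubes.} Write $E_R=E\cap\{\rho<R\}$ and $Q_R=(x_0-R,x_0+R)\times E_R$.

\begin{lemma}\label{lem-gain}
Let $R\ge4\rho_0$, and let $\vf$ be harmonic in $Q_R$ with $\po_\nn\vf=0$ on the cylinders. Then
\[
\|\nabla\po_x\vf\|_{L^2(Q_{R/2})}\le\frac CR\|\nabla\vf\|_{L^2(Q_R)},\qquad
\|\jp\rho^{-1}\nabla\vf\|_{L^2(Q_{R/2})}\le\frac{C\log^2R}R\|\nabla\vf\|_{L^2(Q_R)} .
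\]
\end{lemma}

\begin{proof}
We may assume that $R$ is large and $\|\nabla\vf\|_{L^2(Q_R)}=1$. We shrink the cylinder finitely many times without changing the notation. The function $\po_x\vf$ solves the same problem, so the first estimate is Caccioppoli's inequality. Radial integration gives the two-dimensional Hardy inequality
\begin{equation}\label{hardy}
\|\jp\rho^{-1}f\|_{L^2(E_R)}\le C\log R\,\big(\|\nabla'f\|_{L^2(E_R)}+R^{-1}\|f\|_{L^2(E_R)}\big).
\end{equation}
Applied to $f=\po_x\vf$, it proves the second estimate for this component.

Fix $x$ and put $F=\nabla'\vf\,1_{E_{2\rho_0}}$. Let $g$ have finite energy on $E$ and satisfy $\int\nabla'g\cdot\nabla'\xi=\int F\cdot\nabla'\xi$ for all $\xi$ of finite energy. It is harmonic for $\rho>2\rho_0$. After subtracting a constant, $|g|\le C\|F\|/\rho$ for $\rho>3\rho_0$ and $\|g\|_{L^2(E_{3\rho_0})}\le C\|F\|$, where $\|F\|=\|F\|_{L^2}$. Take $\xi=\chi(\rho/R)(\vf-c)$, where $c$ is the mean of $\vf$ on $R/4<\rho<R/2$. Since $\po_\nn\xi=0$ and $\Delta'\vf=-\vf_{xx}$,
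\[
\|F\|^2=-\int_Eg\,\Delta'\xi\le C\|F\|\Big(\sqrt{\log R}\,\|\vf_{xx}\|_{L^2(E_{R/2})}+R^{-1}\|\nabla'\vf\|_{L^2(E_{R/2})}\Big).
\]
After integration in $x$, the $L^2$ norm of $\nabla\vf$ on $\{\rho<2\rho_0\}$ is at most $CR^{-1}\log R$. Now use local regularity near the cylinders, and Caccioppoli's inequality for the harmonic field $\nabla\vf$ with a cut-off vanishing for $\rho<\rho_0$. This bounds the $L^2$ norm of $\nabla^2\vf$ by $CR^{-1}\log R$. It remains to apply \eqref{hardy} to $\nabla\vf$.
\end{proof}

Suppose that $\vf$ is harmonic in $\Om_+$ with $\po_\nn\vf=0$ on $\Sigma_0$, and that $0\le\beta$ and $\gamma<\beta+1$. Apply Lemma \ref{lem-gain} to $\vf$ and $\po_x\vf$ with $R=x_0/2$, and sum over a geometric sequence of $x_0$. In the inner tubes a finite energy solution has an exponentially decaying gradient. We obtain
\begin{equation}\label{gain}
\|\jp\rho^{-1}\nabla\vf\|_{s,\gamma;\CC}+\|\jp\rho^{-1}\nabla\po_x\vf\|_{s,\gamma+1;\CC}\le C\|\nabla\vf\|_{0,\beta;\Om_+}.
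\end{equation}

\begin{lemma}\label{lem-T}
For $0\le\gamma\le\frac{17}8$,
\[
\|PF\|_{s,\gamma;T}\le C\big(\|F\|_{s,\frac54}+\|\jp\rho^{-7/8}F\|_{s,\gamma;\Om_+}\big).
\]
\end{lemma}

\begin{proof}
The inner tubes are covered by Lemma \ref{lem-w}. For dyadic $R\ge x_1/2$ let $T_R=(R,2R)\times E_{2\rho_0}$ and $N_R=(R/2,4R)\times E_R$. Split $F=F'+F''$ with $F'=F1_{N_R}$. The potential of $PF''$ is harmonic in $N_R$, so Lemmas \ref{lem-gain} and \ref{lem-w} give
\[
\|PF''\|_{L^2(T_R)}\le CR^{-9/4}\log^2R\,\|F\|_{0,\frac54}.
\]
Split $F'$ further into a piece supported in $\rho\le64\rho_0$, for which we use the boundedness of $P$ in $L^2$, and pieces $F_j$ supported in $\rho\sim2^j\rho_0$. Cover $T_R$ with bounded overlap by cylinders of size comparable to $2^j\rho_0$ on whose doubles $F_j=0$. Lemma \ref{lem-gain} gives $\|PF_j\|_{L^2(T_R)}\le C2^{-j}j^2\|F_j\|_{L^2}$. Hence
\[
\|PF'\|_{L^2(T_R)}\le C\|\jp\rho^{-7/8}F\|_{L^2(N_R)} .
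\]
Multiply both estimates by $R^\gamma$ and sum their squares, using $\gamma<\frac94$.
\end{proof}

The next lemma shows that the body has little influence on the far wake.

\begin{lemma}\label{lem-body}
If $F$ is supported in $x\ge x_1$, then $\|PF-P_cF\|_{s,\frac{17}8;T}\le C\|F\|_{0,1}$.
\end{lemma}

\begin{proof}
Let $\nabla\vf_c=-P_cF$. Let $N$ be the union of a large ball and $\{x<0,\ \rho<2\rho_0\}$; outside $N$ the domains $\Om_0$ and $\Om_c$ coincide. In $x<0$ the function $\vf_c$ is harmonic and satisfies the Neumann condition. Lemma \ref{lem-w} and the mirror version of \eqref{gain} give
\[
\|\nabla\vf_c\|_{0,\frac54;N\cap\Om_c}\le C\|F\|_{0,1}.
\]

We transfer $\vf_c$ to a function $\tilde\vf$ on $\Om_0$. Extend its outer part into the upstream tubes, by reflecting in $\nu$ and interpolating with its mean over the cross-section of the collar. Near the body, subtract a mean value on each end of $\Om_0$ and multiply by a cut-off. Then $\nabla\tilde\vf=\nabla\vf_c$ outside $N$, and Poincar\'e's inequality gives $\|\nabla\tilde\vf\|_{0,\frac54;N\cap\Om_0}\le C\|F\|_{0,1}$.

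Conversely, a test function $\xi$ on $\Om_0$ can be cut off to constants near the body and continued by constants into the upstream inner tubes. This gives $\tilde\xi$ on $\Om_c$ with $\nabla\tilde\xi=\nabla\xi$ outside $N$ and $\|\nabla\tilde\xi\|_{0,-\frac54}\le C\|\nabla\xi\|_{0,-\frac54}$. Since $\int_{\Om_c}(F+\nabla\vf_c)\cdot\nabla\tilde\xi=0$, subtraction leaves only integrals over $N$, and
\[
\Big|\int_{\Om_0}(F+\nabla\tilde\vf)\cdot\nabla\xi\Big|\le C\|F\|_{0,1}\|\nabla\xi\|_{0,-\frac54}.
\]
By the Hahn--Banach theorem, $PF+\nabla\tilde\vf=P\tilde F$ for a field with $\|\tilde F\|_{0,\frac54}\le C\|F\|_{0,1}$. Lemma \ref{lem-w} then bounds $\|PF-P_cF\|_{0,\frac54;\Om_+}$ by $C\|F\|_{0,1}$. In $\Om_+$ this difference is the gradient of a harmonic function satisfying the Neumann condition, so \eqref{gain} applies with $\beta=\frac54$.
\end{proof}

{\bf Step 3. The pressure jump of $\uu_0$.} Put $\ww=\uu_0-\uu_c$ in $\Om_+$. It has no circulation, so $\ww=\nabla\vf_0$, where $\vf_0$ is harmonic and $\po_\nn\vf_0=0$ on $\Sigma_0$. Lemmas \ref{lem-ab} and \ref{lem-w} and estimate \eqref{gain} give
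\begin{equation}\label{w}
\|\ww\|_{s,\frac13;\Om_+}+\|\jp\rho^{-1}\ww\|_{s,\frac54;\CC}+\|\jp\rho^{-1}\po_x\ww\|_{s,\frac94;\CC}<\infty .
\end{equation}

Vertical translation plays a special role. On $\po D$ define $e=\nn\cdot\ee_z$, and on $E$ define $v=\vv\cdot\ee_z-V$. The function $v$ is harmonic, even in $y$, and $O(\jp\rho^{-2})$. The matrix $\nabla'\vv$ is symmetric and trace free, and $\vv=Y'$ on $\po D$. Hence $\po_\theta\vv=-\kappa\nn$ and $\po_\nn\vv=-\kappa Y'$. It follows that
\begin{equation}\label{ev}
\oint e\,d\theta=0,\qquad \po_\theta v=-\kappa e,\qquad \po_\nn v=-\po_\theta e\qquad\text{on }\po D.
\end{equation}
For $f$ on $\R\times\T$ put $f_e(x)=\oint fe\,d\theta$. Let $\YY$ be the space of real $f$ supported in $x\ge0$ with
\[
\|f\|_\YY=|f|_{s-\frac12,1}+|\po_xf|_{s-\frac32,2}+\|\jp x^2f_e\|_{L^2(\R)}<\infty .
\]
Finally, let $\chi_L(x)$ be $1-\chi(x/2L)$ for $x\ge0$ and zero for $x<0$. It vanishes for $x\le L/2$ and equals $1$ for $x\ge L$.

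\begin{lemma}\label{lem-f0}
The function $f_0=\TT(0,0)$ satisfies $\|\chi_Lf_0\|_\YY\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
We have $f_0=[\uu_c\cdot\ww+\frac12|\ww|^2]$. By \eqref{w}, $|f_0|_{s-\frac12,\frac54}$ and $|\po_xf_0|_{s-\frac32,\frac94}$ are finite on $x\ge x_1$. It remains to show that $x^2(f_0)_e\in L^2$. This is clear for the inner and the quadratic terms. The outer linear term is $\oint e(U\po_x\vf_0+\po_\theta\vf_0)$. Since $\oint e=0$, its first part is controlled by $\po_\theta\po_x\vf_0$, and hence by \eqref{w}.

By \eqref{ev} the second part is $\oint\vf_0\,\po_\nn v$. Apply Green's formula on $E$ to $\vf_0-c$ and $\chi(4\rho/x)v$, where $c$ is the mean of $\vf_0$ on $x/16<\rho<x/8$. The function $\Delta'(\chi v)$ is $O(x^{-4})$ and is supported in this annulus. Therefore
\[
\Big|\oint\vf_0\,\po_\nn v\Big|\le C\sqrt{\log x}\,\|\jp\rho^{-1}\po_x^2\vf_0\|_{L^2(E_{x/8})}+Cx^{-2}\|\ww\|_{L^2(E_{x/8})}.
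\]
By \eqref{w}, the right-hand side times $x^2$ is square integrable.
\end{proof}

{\bf Step 4. The nonlinear problem.} For $k\ne0$ define operators $N^\pm(k)$ on $\po D$ as follows. If $\vf\in H^1(E)$ is even in $y$, $(\Delta'-k^2)\vf=0$ and $\po_\nn\vf=g$ on $\po D$, then $N^+(k)g=-\vf|_{\po D}$. If $\vf$ solves the same equation and boundary condition in $D$, then $N^-(k)g=\vf|_{\po D}$. Let $\LL$ be the Fourier multiplier in $x$ with symbol
\begin{equation}\label{L}
\LL(k)=-(ikU+\po_\theta)N^+(k)(ikU+\po_\theta)+W^2k^2N^-(k)-\kappa .
\end{equation}
We shall see in \S\ref{sec-lin} that it is bounded from $H^{s+\frac12}(\R\times\T)$ to $H^{s-\frac12}(\R\times\T)$.

\begin{proposition}\label{prop-exp}
There are $\varepsilon_0>0$, independent of $L$, and $\delta_L>0$ such that \eqref{fixed} has a unique solution with $\|\nabla\vf\|_{s,1}<\infty$ whenever $\|q\|_\XX\le\varepsilon_0$ and $0\le\delta\le\delta_L$. It satisfies $\|\nabla\vf\|_{s,1}\le C\|q\|_\XX+C_L\delta$. On $x\ge x_1$,
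\begin{equation}\label{expansion}
\TT(q,\delta)=f_0+\LL h+\RR_1q+\RR_2(q,\delta),\qquad h=\eta+\zeta e,
\end{equation}
where $\RR_1$ is linear and independent of $L$, and
\begin{gather*}
|\RR_1q|_{s-\frac12,\frac{17}8}\le C\|q\|_\XX,\qquad |\RR_2(0,\delta)|_{s-\frac12,2}\le C_L\delta,\\
|\RR_2(q,\delta)-\RR_2(q',\delta)|_{s-\frac12,2}\le\big(C\|q\|_\XX+C\|q'\|_\XX+C_L\delta\big)\|q-q'\|_\XX .
\end{gather*}
\end{proposition}

\begin{proof}
The displacement \eqref{Xi} is linear in $(q,\delta)$. The part due to $\delta$ is smooth, compactly supported and $O(C_L\delta)$. Let $\Xi^q=\Xi_1+\Xi_2^q$ be the part due to $q$; it is supported in the closure of $\CC$. The matrix $D\Xi_1$ involves only $\zeta'$ and $\zeta/x$. Let $m_j$ be the supremum of the $H^s$ norms of $D\Xi_1$, $D\Xi_2^q$ and $\zeta'$ over the unit balls centered in $|x-j|\le1$. Then
\begin{equation}\label{mj}
\sum_jj^2m_j^2\le C\|q\|_\XX^2,\qquad\text{and in particular}\qquad m_j\le C\|q\|_\XX/j .
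\end{equation}
The fields $A$ and $Z$ are analytic functions of $D\Xi_1$, $D\Xi_2$ and $\zeta'G$, and $H^s$ is an algebra on unit balls. Thus multiplication by $A-I$ is small, and it gains one power of $\jp r$.

Write $A-I=A_1+A_2$ and $Z-\uu_\infty=Z_1+Z_2$, where $A_1,Z_1$ are the parts linear in $q$ at $\delta=0$. Equation \eqref{fixed} becomes $\nabla\vf=-P(F_1+F_w+F_2)$, with
\[
F_1=A_1(\uu_c-\uu_\infty)+Z_1,\qquad F_w=A_1\ww,\qquad F_2=A_2(\uu_0-\uu_\infty)+Z_2+(A-I)\nabla\vf .
\]
The field $\uu_c-\uu_\infty$ is square integrable on cross-sections, and $Z-\uu_\infty$ is supported in $\rho\le2\rho_0$. Hence \eqref{mj} and \eqref{w} give
\begin{gather*}
\|F_1\|_{s,1}+\|F_w\|_{s,\frac54}+\|\jp\rho^{-7/8}F_w\|_{s,\frac{17}8}\le C\|q\|_\XX,\\
\|F_2\|_{s,2}\le C\|q\|_\XX^2+C_L\delta+(C\|q\|_\XX+C_L\delta)\|\nabla\vf\|_{s,1}.
\end{gather*}
For the third norm we used $\jp r^{9/8}\jp\rho^{-7/8}\le\jp r^{5/4}\jp\rho^{-1}$. By Lemma \ref{lem-w} with $\beta=1$, a Neumann series solves \eqref{fixed}, and the solution is Lipschitz in $q$. The same product estimates, applied to differences, show that $q\mapsto F_2$ has Lipschitz constant $C\|q\|_\XX+C\|q'\|_\XX+C_L\delta$ in $\|\cdot\|_{s,2}$.

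On $T$ write $\uu\circ\Psi=\uu_c+\ww+\uu_1+\uu_2+\uu_3$, where
\[
\uu_1=-(D\Xi^q)^\top(\uu_c-\uu_\infty)-P_cF_1,\qquad
\uu_2=(P_c-P)F_1-PF_w-(D\Xi^q)^\top\ww .
\]
Lemmas \ref{lem-w}, \ref{lem-T} and \ref{lem-body} give $\|\uu_1\|_{s,1;T}+\|\uu_2\|_{s,\frac{17}8;T}\le C\|q\|_\XX$. The remainder $\uu_3$ consists of $-PF_2$, of products of at least two factors $D\Xi$ or $\nabla\vf$, and of compactly supported terms containing $\delta$. By Lemma \ref{lem-T} with $\gamma=2$, it obeys in $\|\cdot\|_{s,2;T}$ the bounds claimed for $\RR_2$. Taking traces, we get all the assertions with $[\uu_c\cdot\uu_1]$ in place of $\LL h$ and with $\RR_1q=[\ww\cdot\uu_1+(\uu_c+\ww)\cdot\uu_2]$.

It remains to prove $[\uu_c\cdot\uu_1]=\LL h$. By density we may take $q$ smooth and compactly supported. Write $\Xi=\Xi^q$, $\tilde\uu=\uu_c-\uu_\infty$, $\nabla\vf_c=-P_cF_1$ and $\vf'=\vf_c-\Xi\cdot\tilde\uu$. Since $A_1=(\dv\Xi)I-D\Xi-D\Xi^\top$ and $\tilde\uu$ is free of divergence and curl,
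\[
A_1\tilde\uu+\nabla(\Xi\cdot\tilde\uu)=\curl(\tilde\uu\times\Xi),\qquad \uu_1=\nabla\vf'+(\Xi\cdot\nabla)\uu_c .
\]
The field $Z_1$ is divergence free and has the normal trace of $\curl(\uu_\infty\times\Xi)$. Thus $\vf'$ is harmonic, has finite energy, and satisfies on each side
\[
\po_\nn\vf'=-\nn\cdot\curl(\uu_c\times\Xi)=\uu_c\cdot\nabla h,\qquad h=\Xi\cdot\nn .
\]
The operator $\uu_c\cdot\nabla$ is $U\po_x+\po_\theta$ outside and $W\po_x$ inside. Moreover $\Xi\cdot\nabla(|\uu_c|^2/2)$ equals $-\kappa h$ outside and $0$ inside. The Fourier transform in $x$ now gives \eqref{L}.
\end{proof}

\section{The linearized operator on the wake}\label{sec-lin}

The goal of this section is an approximate right inverse of $\LL$.

\begin{proposition}\label{prop-inv}
Let $U\notin\mathcal N$ and $d\ge d_0(U)$. There are bounded linear maps $\Sol:\YY\to\XX$ and $\EE$ such that, for $(\zeta,\eta)=\Sol f$,
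\[
\LL(\eta+\zeta e)=f+\EE f\quad\text{on }x\ge x_1,\qquad |\EE f|_{s-\frac12,\frac{17}8}\le C\|f\|_\YY .
\]
\end{proposition}

For $h=\sum h_me^{im\theta}$ put $\|h\|_{\sigma,k}^2=\sum(1+k^2+m^2)^\sigma|h_m|^2$, and let $\jp{f,h}=\oint f\bar h\,d\theta$. For real $k$ the operator $\LL(k)$ is symmetric. The operators $N^\pm$ come from Neumann-to-Dirichlet maps of smooth cylinders. Hence, away from $k=0$, $\LL$ is a pseudodifferential operator of order one with principal symbol
\[
\big((Uk+m)^2+W^2k^2\big)(k^2+m^2)^{-1/2}.
\]
It is elliptic. Consequently, for $\sigma\ge-\frac12$ and $k$ bounded away from zero,
\begin{equation}\label{ell}
\|h\|_{\sigma+1,k}\le C\big(\|\LL(k)h\|_{\sigma,k}+\|h\|_{\frac12,k}\big),
\end{equation}
and each $k$-derivative of $\LL(k)$ is uniformly bounded from $\|\cdot\|_{\sigma+1,k}$ to $\|\cdot\|_{\sigma,k}$. In Steps 1--3 the constants depend only on $U$, unless stated otherwise. Afterwards $d$ is fixed.

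{\bf Step 1. One circular tube.} Let $\LL^0(k)$ be the operator \eqref{L} for the unit disc alone in the plane. It multiplies $e^{im\theta}$ by
\[
\Lambda(m,k)=\frac{(Uk+m)^2}{\lambda^+_{|m|}}+\frac{W^2k^2}{\lambda^-_{|m|}}-1,\qquad
\lambda_m^+=m+\frac{|k|K_{m-1}}{K_m},\qquad \lambda_m^-=m+\frac{|k|I_{m+1}}{I_m},
\]
where the modified Bessel functions are evaluated at $|k|$. This is the dispersion relation of a swirling jet at zero frequency; see \cite{LDH,Rot,MM}. The trace inequality and the behavior of $\lambda_0^\pm$ at $k=0$ give $|\Lambda|\le C(1+|m|+|k|)$.

\begin{lemma}\label{lem-sym}
For $m\ne\pm1$ one has $\Lambda(m,k)\ge c(1+|m|+|k|)$. Moreover $\Lambda(\pm1,k)=\pm2Uk+o(k)$ as $k\to0$, and $\Lambda(\pm1,k)\ge c|k|$ for large $|k|$. For $U$ outside a bounded countable set $\mathcal N$, the product $\Lambda(1,k)\Lambda(-1,k)$ has finitely many real zeros $k\ne0$, all simple.
\end{lemma}

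\begin{proof}
For $m\ge1$ we have $\lambda_m^\pm\le m+|k|$. Also $k^2/\lambda_0^-\ge\max(2,|k|)$. This settles the case $m=0$ and the case of large $|m|+|k|$. For $m\ge2$ the recurrence relations give $K_{m-1}/K_m\le|k|/(2m-2)$ and $I_{m+1}/I_m\le|k|/(2m+2)$. Hence $\lambda_m^++\lambda_m^-\le2m+\frac23k^2$. Using $W^2=U^2+1$ and the Cauchy--Schwarz inequality,
\[
\Lambda(\pm m,k)+1\ge\frac{m^2}{\lambda_m^++\lambda_m^-}+\frac{k^2}{\lambda_m^-}\ge\frac{m^2+k^2}{2m+\frac23k^2}>1\qquad(k\ne0).
\]
At $k=0$ we have $\Lambda(\pm m,0)=m-1>0$. The first assertion follows by compactness. The behavior of $\Lambda(\pm1,k)$ at zero follows from $\lambda_1^\pm=1+O(k^2\log|k|)$.

The function $\Lambda(1,k)=\Lambda(-1,-k)$ is analytic for $k\ne0$, so it has finitely many zeros. It has no nonzero root in common with $\Lambda(-1,k)$, since their difference is $4Uk/\lambda_1^+$. For fixed $k\ne0$ it is a quadratic polynomial in $U$. The minimum of this polynomial is analytic in $k$ and tends to infinity with $|k|$, so it vanishes for only countably many $k$. All other zeros lie on analytic curves $U=U(k)$, and a zero which is multiple in $k$ is a critical point of such a curve. There are only countably many critical values, so $\mathcal N$ is countable.

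Finally, the zeros satisfy $|k|\le C/U$ for large $U$, and $\Lambda(1,\xi/U)\to2\xi(\xi+1)$ in $C^1_{\rm loc}$ as $U\to\infty$. Hence $\mathcal N$ is bounded.
\end{proof}

{\bf Step 2. Comparison with the pair.} Put $\mu=d^{-1/2}$. On $E^+=E\cap\{y>0\}$ define
\[
a_k(\vf,\xi)=\int_{E^+}\big(\nabla'\vf\cdot\nabla'\bar\xi+k^2\vf\bar\xi\big),\qquad \|\vf\|_k^2=a_k(\vf,\vf).
\]
Given $h$, let $\vf_h$ solve $a_k(\vf_h,\xi)=-\jp{(ikU+\po_\theta)h,\xi}$ for all $\xi\in H^1(E^+)$. Then
\[
\jp{\LL(k)h,h'}=a_k(\vf_h,\vf_{h'})+Q^-(h,h')-\jp{\kappa h,h'},\qquad Q^-(h,h')=W^2k^2\jp{N^-h,h'} .
\]

\begin{lemma}\label{lem-comp}
For all real $k\ne0$, $\ \|(\LL(k)-\LL^0(k))h\|_{-\frac12,k}\le C\mu\|h\|_{\frac12,k}$.
\end{lemma}

\begin{proof}
By symmetry it suffices to compare quadratic forms. We have
\[
\|\vf_h\|_k^2=\sup_\xi|\jp{(ikU+\po_\theta)h,\xi}|^2/\|\xi\|_k^2,
\]
and a similar formula for $Q^-$. There is a diffeomorphism of the plane which takes $Y(\theta)$ to $\omega=e^{i\theta}$, is the identity for $|\omega|\ge2$, and is $O(1/d)$-close to the identity in $C^1$. It changes both suprema by factors $1+O(1/d)$. Also $\kappa=1+O(1/d)$. So we may assume that $D$ is the unit disc.

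The supremum for $E^+$ lies between those for $\{|\omega|>1\}$ and for the annulus $\{1<|\omega|<d\}$. If $|k|\ge\mu$, the last two differ by a factor $1+O(\mu)$, because multiplication by $\chi(|\omega|/d)$ increases $\|\xi\|_k$ by at most the factor $1+C/(d|k|)$.

If $|k|\le\mu$, we separate variables. For $m\ne0$, both multipliers are $(Uk+m)^2$ times a number between
\[
\frac1{|m|+|k|}\qquad\text{and}\qquad\frac{1+d^{-2|m|}}{|m|(1-d^{-2|m|})},
\]
where the upper bound is the value for the annulus at $k=0$. For $m=0$, both lie between $0$ and $C(k^2\log d+d^{-2})$. Indeed, a radial function on the annulus satisfies $|\xi(1)|^2\le C(\log d\,\|\nabla'\xi\|^2+d^{-2}\|\xi\|^2)$. The lemma follows.
\end{proof}

Let $k_1^0,\dots,k_J^0$ be the zeros in Lemma \ref{lem-sym}. By Lemmas \ref{lem-sym} and \ref{lem-comp}, there is $M=M(U)$ such that, for large $d$, $\LL(k)$ is invertible when $|k|\ge M\mu$ and $k$ lies outside small fixed neighborhoods of the $k_j^0$. The inverse is uniformly bounded from $\|\cdot\|_{-\frac12,k}$ to $\|\cdot\|_{\frac12,k}$ for large $|k|$.

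In a small complex disc around $k_j^0$, the operator $\LL(k)$ is holomorphic and bounded uniformly in $d$, by the Lax--Milgram lemma. Lemma \ref{lem-comp} and the two-constants theorem show that $\LL(k)\to\LL^0(k)$ uniformly on a smaller disc as $d\to\infty$. Only one Fourier mode of $\LL^0$ is critical at $k_j^0$. The Schur complement with respect to the other modes is a scalar holomorphic function, real for real $k$, which converges to $\Lambda(\pm1,k)$. By Rouch\'e's theorem it has exactly one zero $k_j$, which is simple and real. Thus $\LL(k)^{-1}$ has a simple pole at $k_j$. Its residue $R_j$ has rank one, and it is smoothing by \eqref{ell}.

{\bf Step 3. Long waves.} Here the interaction of the two tubes is not a small perturbation; it is responsible for the instability found by Crow \cite{Crow}. Let $\Pi$ be the orthogonal projection onto $\{h:\jp{h,\sin\theta}=0\}$. Define the rescaled operator
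\[
\widetilde\LL(k)(a,h^\flat)=\big(k^{-1}\jp{\LL(k)h,e},\ \Pi\LL(k)h\big),\qquad h=\frac ake+h^\flat,\quad a\in\mathbb C,\quad \Pi h^\flat=h^\flat .
\]

\begin{lemma}\label{lem-long}
If $d\ge d_0(U)$, then $\widetilde\LL(k):\mathbb C\times\Pi H^{1/2}\to\mathbb C\times\Pi H^{-1/2}$ and its inverse are bounded uniformly for $0<|k|\le M\mu$. The bounds may depend on $d$.
\end{lemma}

\begin{proof}
By \eqref{ev}, $\vf_e=-v+k\vf^\sharp$, where
\[
a_k(\vf^\sharp,\xi)=-iU\jp{e,\xi}+k\int_{E^+}v\bar\xi .
\]
We have $\oint e=0$, and $\|v\|_{L^2}^2\le C\log d$ by Lemma \ref{lem-pair}. Hence $\|\vf^\sharp\|_k\le C\sqrt{\log d}$. Using \eqref{ev} again,
\[
(ikU+\po_\theta)\vf_e-\kappa e=k\big(-iUv+(ikU+\po_\theta)\vf^\sharp\big).
\]
Since $\jp{(ikU+\po_\theta)\vf^\sharp,h}=a_k(\vf^\sharp,\vf_h)$, we obtain the identity
\begin{equation}\label{key}
k^{-1}\jp{\LL(k)e,h}=-iU\big(\jp{v,h}+\jp{e,\vf_h}\big)+k\int_{E^+}v\bar\vf_h+k^{-1}Q^-(e,h).
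\end{equation}
The form $Q^-$ is nonnegative and bounded, and $Q^-(h,h)\le Ck^2\|h\|_{L^2}^2$ if $\oint h=0$. We apply \eqref{key} three times.

For general $h$, the bound $\|\vf_h\|_k\le C\|h\|_{H^{1/2}}$ gives
\begin{equation}\label{e1}
|k^{-1}\jp{\LL(k)e,h}|\le C\sqrt{\log d}\,\|h\|_{H^{1/2}} .
\end{equation}
For $h=e$, inserting $\vf_e=-v+k\vf^\sharp$ gives
\begin{equation}\label{e2}
k^{-2}\jp{\LL(k)e,e}=-iU\jp{e,\vf^\sharp}-\|v\|_{L^2(E^+)}^2+k\int_{E^+}v\,\overline{\vf^\sharp}+O(1)=O(\log d).
\end{equation}
For $h=\cos\theta$, compare $\vf_h$ with $\chi(|\omega|/d)\sin(\arg\omega)/|\omega|$, transplanted by the diffeomorphism of Lemma \ref{lem-comp}. This function solves the equation for $\vf_h$ up to an error of dual norm $C(d^{-1}+|k|\sqrt{\log d})$. Hence $\|k\vf_h\|_{L^2}$ and $\jp{e,\vf_h}-\pi$ are $O(\mu\sqrt{\log d})$. On $\po D$ we have $v=\cos\theta+O(1/d)$. Therefore
\begin{equation}\label{e3}
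k^{-1}\jp{\LL(k)e,\cos\theta}=-2\pi iU+O(\mu\log d).
\end{equation}

Write $h^\flat=c\cos\theta+h'$, where $h'$ has no modes $\pm1$. By Lemmas \ref{lem-sym} and \ref{lem-comp}, the form of $\LL(k)$ is uniformly coercive in $h'$, and $|\jp{\LL(k)\cos\theta,h}|\le C\mu\|h\|_{H^{1/2}}$ for all $h$. Eliminate $h'$. By \eqref{e1}--\eqref{e3}, the resulting Hermitian matrix in $(a,c)$ is
\[
\begin{pmatrix}O(\log d)&2\pi iU+O(\mu\log d)\\ -2\pi iU+O(\mu\log d)&O(\mu)\end{pmatrix}.
\]
Its determinant is $-4\pi^2U^2+O(\mu\log d)$, which is bounded away from zero for large $d$.
\end{proof}

{\bf Step 4. Regularity at $k=0$.} Represent the outer solution by the single layer potential with kernel
\[
\tfrac1{2\pi}\big(K_0(|k||\cdot-Y|)+K_0(|k||\cdot-Y^*|)\big).
\]
Let $S_k$ be its trace and $B_k$ its outer normal derivative on $\po D$, so that $N^+=-S_kB_k^{-1}$. The series for $K_0$ gives
\[
S_kg=-\frac{\log|k|}\pi\oint g+S_{(0)}g+\cdots,\qquad B_k=B_{(0)}+\cdots,
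\]
where the dots are convergent series in $k^{2j}$ and $k^{2j}\log|k|$, $j\ge1$. The coefficients are bounded from $H^\sigma$ to $H^{\sigma+1}$ for $S_k$, and on $H^\sigma$ for $B_k$.

The operator $B_{(0)}$ is $-\frac12I$ plus a compact operator, and $\oint B_{(0)}g=-\oint g$. If $B_{(0)}g=0$, the logarithmic potential of $g$ therefore decays. It vanishes in $E$, hence in $D$, and so $g=0$. Thus $B_{(0)}$ is invertible.

In \eqref{L} the bare logarithm in $S_k$ is multiplied by $O(k^2)$. Indeed, $ikU+\po_\theta$ acts on constants as $ikU$, and
\[
\oint B_k^{-1}(ikU+\po_\theta)h=-ikU\oint h+O(k^2\log|k|).
\]
The operator $k^2N^-(k)$ is analytic at zero, since zero is a simple Neumann eigenvalue of $D$. Hence, as operators from $H^{\sigma+1}$ to $H^\sigma$,
\begin{equation}\label{small}
\LL(k)=\LL_0+k\LL_1+k^2\LL_2+k^2\log|k|\,\LL_3+\LL_4(k),\qquad \|\po_k^j\LL_4\|\le C_j|k|^{3-j}\log^2|k| .
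\end{equation}
Here $\LL_0=-\po_\theta S_{(0)}(-B_{(0)})^{-1}\po_\theta-\kappa$ modulo a smoothing operator, so it is elliptic of order one.

Estimates \eqref{e1} and \eqref{e2} force $\LL_0e=0$ and $\jp{\LL_1e,e}=\jp{\LL_3e,e}=0$. Therefore $\widetilde\LL(k)$ has a limit $\widetilde\LL(0)$, and $\|\po_k^j(\widetilde\LL(k)-\widetilde\LL(0))\|\le C_j|k|^{7/8-j}$. By Lemma \ref{lem-long} and ellipticity, $\widetilde\LL(0)$ is invertible from $\mathbb C\times\Pi H^{s+\frac12}$ to $\mathbb C\times\Pi H^{s-\frac12}$. It follows that, for small $k$,
\begin{equation}\label{small-inv}
\big\|\po_k^j\big(\widetilde\LL(k)^{-1}-\widetilde\LL(0)^{-1}\big)\big\|\le C_j|k|^{7/8-j}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop-inv}]
We use two standard facts about operator-valued multipliers.
\begin{enumerate}
\item[(a)] Suppose that a symbol and each of its $k$-derivatives are uniformly bounded. Then the operator, localized between unit intervals at distance $n$, has norm $O(\jp n^{-N})$ for every $N$. In particular it preserves polynomial weights.
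\item[(b)] Suppose that a compactly supported symbol is smooth up to a term whose $j$-th derivatives are $O(|k|^{\alpha-j})$, with $\alpha>0$. Then its kernel is smooth and is $O(\jp x^{-1-\alpha})$ together with all derivatives.
\end{enumerate}
Both follow by integration by parts in $k$, in the second case after a dyadic decomposition.

Put $k_0=0$ and $\hat f(k,\theta)=\int e^{-ikx}f\,dx$. The functions $e^{-ik_0x},\dots,e^{-ik_Jx}$ and $x$ are linearly independent on $(-1,0)$. Choose a dual family $\vartheta_0,\dots,\vartheta_J,\vartheta$ in $C_c^\infty(-1,0)$, and set
\[
\tilde f=f-\sum_{j=0}^J\vartheta_j(x)\hat f(k_j,\theta)-\frac{\vartheta(x)e(\theta)}{\jp{e,e}}\int xf_e\,dx .
\]
Then $\tilde f=f$ for $x\ge0$, it is supported in $x\ge-1$, and it obeys the same bounds as $f$. Its Fourier transform vanishes at $k_0,\dots,k_J$, and $\int x\tilde f_e\,dx=0$.

Let $\chi_j(k)$ be cut-offs equal to $1$ near $k_j$, with small disjoint supports. We write
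\[
\LL(k)^{-1}=\chi_0\LL(k)^{-1}+\sum_{j\ge1}\frac{\chi_jR_j}{k-k_j}+\mathcal M(k)
\]
and apply the three parts to $\tilde f$. All bounds below are multiples of $\|f\|_\YY$.

By Step 2 and \eqref{ell}, the symbol $\mathcal M$ satisfies (a) from $\|\cdot\|_{s-\frac12,k}$ to $\|\cdot\|_{s+\frac12,k}$. Its contribution is bounded in $|\cdot|_{s+\frac12,1}$ and decays rapidly as $x\to-\infty$.

The contribution of the pole $k_j$ is the smooth and smoothing multiplier $\chi_jR_j/(ik)$ applied to
\[
ie^{ik_jx}\int_{-\infty}^xe^{-ik_jx'}\po_x\tilde f(x')\,dx' .
\]
The integral over the whole line vanishes. By Hardy's inequality this function, multiplied by $\jp x$, is square integrable. It is supported in $x\ge-1$. So this contribution has the same two properties.

For the part near zero, put
\[
g=\Big(i\int_{-\infty}^x\tilde f_e\,dx',\ \Pi\tilde f\Big),\qquad (a,h^\flat)=(\chi_0\widetilde\LL^{-1})(-i\po_x)\,g .
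\]
By Hardy's inequality and the moment conditions, $\jp xg\in L^2(\R;\mathbb C\times H^{s-\frac12})$ and $\int g\,dx=0$. Also $g$ is supported in $x\ge-1$. By \eqref{small-inv} and (b), the kernel $\mathsf k$ of $\chi_0\widetilde\LL^{-1}$ is $O(\jp x^{-15/8})$ with all derivatives. We have
\[
\|\jp x\,\mathsf k*g\|_{L^2}\le C\big(\|\jp x\mathsf k\|_{L^2}\|g\|_{L^1}+\|\mathsf k\|_{L^1}\|\jp xg\|_{L^2}\big).
\]
Thus $(a,h^\flat)$ and all its $x$-derivatives lie in $\jp x^{-1}L^2(\R;\mathbb C\times H^{s+\frac12})$. They are $O(|x|^{-15/8})$ as $x\to-\infty$, and $\int a\,dx=0$. Therefore $\zeta=i\int_{-\infty}^xa$ belongs to $L^2$ and is $O(|x|^{-7/8})$ as $x\to-\infty$. Since $\hat\zeta=\hat a/k$, the contribution of $\chi_0\LL^{-1}$ is $\zeta e+h^\flat$.

Let $\eta$ be the sum of $h^\flat$ and the first two contributions. Then $h=\eta+\zeta e$ solves $\LL h=\tilde f$, and $(\zeta,\eta)$ has finite $\XX$-norm. Since $\LL$ is a real operator, we may take real parts. Choose a smooth $\chi_*(x)$ equal to $0$ for $x\le2x_1$ and to $1$ for $x\ge3x_1$. Define
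\[
\Sol f=\chi_*\,(\zeta,\eta),\qquad \EE f=-\LL\big((1-\chi_*)h\big).
\]
The $H^{s+\frac12}$ norm of $(1-\chi_*)h$ on the unit interval around $l$ is $O(\jp l^{-7/8})$, and it vanishes for $l>3x_1+1$. By \eqref{small}, (a) and (b), the operator $\LL$, localized between unit intervals at distance $n$, has norm $O(\jp n^{-23/8})$. The $H^{s-\frac12}$ norm of $\EE f$ on the unit interval around $n\ge x_1$ is therefore at most
\[
C\|f\|_\YY\sum_{l\le3x_1+1}\jp{n-l}^{-23/8}\jp l^{-7/8}\le C\|f\|_\YY\,n^{-11/4}.
\]
Since $\frac{11}4-\frac{17}8>\frac12$, the proposition follows.
\end{proof}

\section{Construction and properties of the vortex sheets}

\begin{proof}[Proof of the {\bf Main Theorem}]
We seek $q=\Sol g$ with $g\in\YY$. By Propositions \ref{prop-exp} and \ref{prop-inv}, on $x\ge x_1$,
\[
\TT(\Sol g,\delta)=g+\mathcal G(g),\qquad \mathcal G(g)=f_0+\EE g+\RR_1\Sol g+\RR_2(\Sol g,\delta).
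\]
For $L>2x_1$ consider the equation
\begin{equation}\label{fp}
g=-\chi_L\mathcal G(g).
\end{equation}
Uniformly in $L$ we have
\[
\|\chi_Lf\|_\YY\le C|f|_{s-\frac12,2},\qquad \|\chi_Lf\|_\YY\le CL^{-1/8}|f|_{s-\frac12,\frac{17}8}.
\]
On the ball $\|g\|_\YY\le\varepsilon_1$, the right-hand side of \eqref{fp} therefore has Lipschitz constant at most $C(L^{-1/8}+\varepsilon_1)+C_L\delta$. Its norm at $g=0$ is at most $\|\chi_Lf_0\|_\YY+C_L\delta$.

Choose first $\varepsilon_1$ small. Then take $L$ large, using Lemma \ref{lem-f0}, and finally take $\delta>0$ small. The map is a contraction of the ball, so \eqref{fp} has a solution. For $q=\Sol g$ we get $\TT(q,\delta)=(1-\chi_L)\mathcal G(g)$, which vanishes for $x\ge L$. This solves the {\bf Reduced Problem}, and the choices can be made so that $\|q\|_\XX+\|\delta t_L\|_{C^s}\le\varepsilon$.

Define $\uu$ by \eqref{ansatz} and $p$ by Bernoulli's law. By \S3, $\uu$ is irrotational, divergence free and tangent to $\po B$ and to both sides of $\Sigma$, and $[p]=0$ on $\Sigma$. Estimate \eqref{main-est} follows from \eqref{u0}, \eqref{w}, \eqref{mj}, Lemmas \ref{lem-ab} and \ref{lem-w}, and the bound for $\nabla\vf$. By Sobolev embedding it implies that $\uu$ is bounded, is $C^{s-2}$ up to the boundary, and has the required limit at infinity. Finally $|[\uu_c]|\ge1$, while $\uu\circ\Psi-\uu_c$ is uniformly small for $x\ge L$. Hence $\uu^+\ne\uu^-$ on $\Sigma$.
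\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-force}]
This is the classical computation in the Trefftz plane; see \cite{Saf}. Let $S_R$ be the boundary of the cube $[-R,R]^3$, with outer normal $\mathbf N$, and put $\tilde\uu=\uu-\uu_\infty$. Since $(\uu,p)$ is a weak solution and $\int_{S_R}\uu\cdot\mathbf N=0$, for large $R$ we have
\begin{equation}\label{balance}
\mathbf F=-\int_{S_R}\big(p\mathbf N+(\uu\cdot\mathbf N)\uu\big)
=\uu_\infty\times\int_{S_R}\mathbf N\times\tilde\uu-\int_{S_R}\Big((\tilde\uu\cdot\mathbf N)\tilde\uu-\tfrac12|\tilde\uu|^2\mathbf N\Big).
\end{equation}

The sheets meet $S_R$ in two closed curves on the face $x=R$. Orient them counterclockwise, and call their union $\gamma_R$. Off these curves $\tilde\uu$ is irrotational, so Stokes' theorem gives
\[
\int_{S_R}\mathbf N\times\tilde\uu\,dS=\oint_{\gamma_R}\xx\ \big([\uu]\cdot d\boldsymbol\ell\big).
\]
The $x$- and $z$-components vanish by symmetry. On the right-hand curve $[\uu]\cdot d\boldsymbol\ell\to d\theta$ as $R\to\infty$. Hence the $y$-component tends to $2\oint_{\po D}y\,d\theta=\Gamma b$.

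By \eqref{main-est}, $\tilde\uu$ differs from $1_{\{x>0\}}(\uu_c-\uu_\infty)\circ\Psi^{-1}$ by a square integrable field. Along a suitable sequence $R\to\infty$, the $L^2(S_R)$ norm of this field tends to zero. Since $\uu_c-\uu_\infty=O(\jp\rho^{-2})$, only the face $x=R$ contributes to the last integral in \eqref{balance}, and there $\tilde\uu$ may be replaced by $\uu_c-\uu_\infty$.

On $E$ this field is $(0,\vv-V\ee_z)$, which contributes $\mathsf K\ee_x$ to $\mathbf F$. On $D\cup D^*$ it is $(W-U,0,-V)$, which contributes
\[
|D|\big(V^2-(W-U)^2\big)\ee_x+2|D|V(W-U)\ee_z .
\]
This proves \eqref{force}. The formulas for the lift and the drag follow from $V=O(1/d)$, $|D|=\pi+O(1/d)$ and Lemma \ref{lem-pair}(3).
\end{proof}

\end{document}
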